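\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\pp{\boldsymbol{\phi}}
\newcommand\et{\boldsymbol{\eta}}
\newcommand\PP{\boldsymbol{\Phi}}
\newcommand\QQ{\boldsymbol{Q}}
\newcommand\YY{\boldsymbol{Y}}
\newcommand\bg{\boldsymbol{g}}
\newcommand\be{\boldsymbol{e}}
\newcommand\br{\boldsymbol{r}}
\newcommand\bu{\boldsymbol{u}}
\newcommand\ee{\boldsymbol{\varepsilon}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator\sech{sech}

\title[Soliton dynamics for NLKG]{Soliton dynamics for the NLKG equation in dimension three and higher, without symmetry and in the presence of internal modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

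\begin{document}

\begin{abstract}
We study the equation $\partial_t^2\phi-\Delta\phi+\phi-|\phi|^{p-1}\phi=0$ on $\RR^d$ near its unstable soliton $Q$, for $d\geq3$ and $1+\frac4d\leq p<\frac{d+2}{d-2}$. For all $p$ outside a discrete set, we prove that a solution which stays close to the translates of $Q$ in the energy space is asymptotically the sum of a moving soliton and a free wave. No symmetry, spectral condition or Fermi golden rule is assumed.

The case $d=p=3$, which has no internal mode, is due to Nakanishi and Schlag~\cite{NS2}. In general we show that there is at most one internal mode, whose frequency is arbitrarily small in high dimension. We then show that this mode radiates at every small amplitude, because its oscillating tail makes the solution change sign far from the soliton.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
We work with real solutions of the focusing nonlinear Klein-Gordon equation
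\begin{equation}\label{nlkg}
\partial_t^2\phi-\Delta\phi+\phi-f(\phi)=0,\quad (t,x)\in\RR\times\RR^d,\quad f(\phi)=|\phi|^{p-1}\phi,
\end{equation}
in the range
\begin{equation}\label{range}
d\geq3,\qquad 1+\frac4d\leq p<p^*=\frac{d+2}{d-2}.
\end{equation}
The Cauchy problem for $\pp=(\phi,\partial_t\phi)$ is locally well posed in $\HH=H^1\times L^2$, and solutions have locally finite Strichartz norms~\cite{GV,IMN}. The energy and the momentum
\[
E(\pp)=\int\Bigl\{\frac12\bigl(\phi_2^2+|\nabla\phi_1|^2+\phi_1^2\bigr)-\frac{|\phi_1|^{p+1}}{p+1}\Bigr\},\qquad P(\pp)=-\int\phi_2\nabla\phi_1
\]
are conserved. A solution is called \emph{global} if it belongs to $\mathcal C([0,\infty),\HH)$. We write $U(t)=e^{t\mathcal A}$ for the free Klein-Gordon group on $\HH$.

The \emph{soliton} $Q$ is the unique positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$, see~\cite{Kw}. For $|v|<1$, set $\ell_v=(1-|v|^2)^{-1/2}$ and introduce the Lorentz coordinates
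\begin{equation}\label{boost}
t'=\ell_v(t-v\cdot x),\qquad x'=x-vt+(\ell_v-1)\frac{v\cdot(x-vt)}{|v|^2}\,v .
\end{equation}
The function $Q(x')$ solves~\eqref{nlkg}, and $\QQ_v$ denotes its Cauchy data at $t=0$.

The operator obtained by linearizing at $Q$ is
\[
L=-\Delta+1-V,\qquad V=pQ^{p-1}.
\]
For every $1<p<p^*$, it has exactly one negative eigenvalue $-\nu_0^2$, with a normalized radial eigenfunction $Y_0$, and its kernel is spanned by the components of $\nabla Q$, see~\cite{Kw,CGNT}. The vectors $\YY_\pm=(Y_0,\pm\nu_0Y_0)$ are the unstable and stable directions of the linearized flow.

We prove that solutions which are not ejected by this instability scatter to a soliton.

\begin{theorem}\label{th:1}
Let $d\geq3$. There is a set $\mathcal E_d$, with finitely many points in each compact subinterval of $[1+\frac4d,p^*)$, such that for every $p\notin\mathcal E_d$ satisfying~\eqref{range} there exists $\delta>0$ with the following property. If a global solution $\pp$ of~\eqref{nlkg} satisfies
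\begin{equation}\label{stab}
\sup_{t\geq0}\ \inf_{y\in\RR^d}\|\pp(t)-(Q(\cdot-y),0)\|_\HH<\delta,
\end{equation}
then there exist $|v_\infty|<1$, $\et_+\in\HH$ and a $\mathcal C^1$ path $y$ such that $\dot y(t)\to v_\infty$ and
\begin{equation}\label{asymp}
\lim_{t\to+\infty}\|\pp(t)-\QQ_{v_\infty}(\cdot-y(t))-U(t)\et_+\|_\HH=0.
\end{equation}
\end{theorem}

The set $\mathcal E_d$ is defined in Section~\ref{S:modes} from the spectrum of $L$ alone. We make no claim for $p\in\mathcal E_d$.

The next statement is of a standard type. It shows that~\eqref{stab} can be achieved for any small perturbation by adjusting one real parameter.

\begin{theorem}\label{th:2}
Assume~\eqref{range}. There exist $C,\delta_0>0$ such that for each $\ee\in\HH$ with $\|\ee\|_\HH<\delta_0$ there is $|h|\leq C\|\ee\|_\HH$ for which the solution with initial data $(Q,0)+\ee+h\YY_+$ is global and satisfies
\[
\sup_{t\geq0}\ \inf_{y\in\RR^d}\|\pp(t)-(Q(\cdot-y),0)\|_\HH\leq C\|\ee\|_\HH .
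\]
\end{theorem}

\subsection{Related results and comments on the proof}
Our starting point is the theorem of Kowalczyk, Martel and Mu\~noz~\cite{KMM}: for $d=1$ and $p>3$, even solutions which stay near $Q$ converge to it locally. For $p>5$, scattering had been proved in~\cite{KNS}. Both results concern powers for which $L$ has no \emph{internal mode}, that is, no eigenvalue in $(0,1)$. Some one-dimensional cases with an internal mode are treated in~\cite{LL,CMMS}.

The closest earlier work is that of Nakanishi and Schlag~\cite{NS1,NS2}. They show that a solution with zero momentum and energy at most slightly above $E(Q,0)$ blows up, scatters to zero, or is eventually trapped near the translates of $\pm Q$. The proof is written for $d=p=3$, and they point out that this trichotomy extends to all $1+\frac4d<p<p^*$. They prove~\eqref{asymp} for trapped solutions only when $d=p=3$, using the absence of internal modes and of a threshold resonance~\cite{DS,CHS}. Numerically, this spectral property fails for $d=3$ and $p<2.82$, see~\cite{DS}. We show below that it fails in the whole range~\eqref{range} when $d\geq13$. Theorem~\ref{th:1} describes the trapped solutions in all these cases, apart from the powers in $\mathcal E_d$.

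Since the work of Sigal~\cite{Si} and Soffer and Weinstein~\cite{SW}, the damping of an internal mode has been derived from a \emph{Fermi golden rule}, which says that a certain Taylor coefficient of the emitted radiation is nonzero. Usually this is an assumption, or it is obtained for generic nonlinearities~\cite{BC,LLY}. For explicit one-dimensional models the coefficient can sometimes be evaluated~\cite{KMMkink,LL}, or studied as an analytic function of the power~\cite{CM2}. See~\cite{CLY} for recent work on moving kinks. In our setting $Q$ is not explicit, and the order of the relevant coefficient tends to infinity with $d$, while $f$ is not even $\mathcal C^2$.

The proof of Theorem~\ref{th:1} has three parts.

First, a pointwise comparison with a P\"oschl--Teller potential shows that there is at most one internal mode.

Second, we continue this mode into a family of time-periodic profiles, which solve~\eqref{nlkg} up to a source whose size measures their radiation. This is in the spirit of the refined profiles of Cuccagna and Maeda~\cite{CM1}, but the number of harmonics is unbounded as the amplitude tends to zero. The main point is that the source never vanishes. The lower bound comes from the singularity of $f$ at zero and needs no information on the Taylor coefficients. Section~\ref{S:heur} explains the mechanism.

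Third, we show that the source is square integrable in time, since the radiated energy is finite. We handle the motion of the soliton by freezing its parameters on long time windows. The use of integrable local decay to treat a slowly moving potential goes back to Beceanu~\cite{Be} and also appears in~\cite{NS2}.

\subsection{Resonances and internal modes}\label{S:modes}
We say that the threshold is \emph{regular} if $\Delta h+Vh=0$ has no nonzero solution in $\dot H^1(\RR^d)$.

\begin{proposition}\label{pr:spec}
Assume~\eqref{range}. One of the following holds.
\begin{enumerate}[label=\emph{(\alph*)}]
\item The threshold is regular and $L$ has no eigenvalue in $(0,1)$.
\item The threshold is regular and $L$ has exactly one eigenvalue $\omega^2$ in $(0,1)$. It is simple, with a normalized radial eigenfunction $Y$.
\item There is a radial threshold solution and $L$ has no eigenvalue in $(0,1)$.
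\end{enumerate}
If $d\geq13$, then \emph{(b)} holds and $\omega^2<\frac{8(d+1)}{d(d-4)}$.
\end{proposition}

For $\omega\in(0,1)$ and $0\leq n<1/\omega$, set $\kappa_n=(1-n^2\omega^2)^{1/2}$. Let $\Sigma$ be the set of $\omega\in(0,1)$ such that either $1/\omega$ is an integer, or
\begin{equation}\label{tie}
\frac{1-\kappa_n}{k}=\frac{1-\kappa_{n'}}{k'}\quad\text{for some integers } 1\leq n<n'<\frac1\omega,\quad 1\leq k,k'\leq\frac2{\omega^2}.
\end{equation}
Each equation in~\eqref{tie} is algebraic in $\omega$. It is not an identity, since only $\kappa_{n'}$ branches at $\omega=1/n'$. Hence $\Sigma$ is a subset of $(0,\frac12]$ which accumulates only at $0$. We define
\[
\mathcal E_d=\bigl\{p\in[1+\tfrac4d,p^*):\ \text{(c) holds, or (b) holds with }\omega\in\Sigma\bigr\}.
\]

The only odd integer power allowed by~\eqref{range} is $p=3$ with $d=3$. In that case, by~\cite{CHS}, $L$ has no radial eigenvalue in $(0,1]$ and no radial resonance, so (a) holds. Thus $p$ is never an odd integer in case (b).

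\section{Preliminaries}
\subsection{Notation}
We write $r=|x|$ and $\langle g,h\rangle=\int gh$. The letter $c$ denotes small positive constants which may change from line to line. The function $Q$ is decreasing, and
\begin{equation}\label{Qinf}
Q(r)=c_Q\,r^{-\frac{d-1}2}e^{-r}\bigl(1+O(r^{-1})\bigr),\qquad Q'/Q\to-1\qquad(r\to\infty).
\end{equation}
In this section $\beta=\frac2{p-1}$ and $\nu=\frac{d-2}2$, so that~\eqref{range} reads $\nu<\beta\leq\nu+1$.

\subsection{Proof of Proposition~\ref{pr:spec}}
A dot denotes here the derivative in $s=\log r$. Set
\[
X=-\frac{rQ'}Q,\qquad H=\frac{r^2Q^{p-1}}{\beta+1},\qquad D=X^2-2\nu X+\beta H-r^2 .
\]
The equation of $Q$ becomes
\begin{equation}\label{EF}
\dot X=H+D,\qquad \dot H=\tfrac2\beta H(\beta-X).
\end{equation}
The classical Pohozaev computation gives
\begin{equation}\label{poho}
\frac{d}{dr}\bigl(r^{d-2}Q^2D\bigr)=2r^{d-1}Q^2\Bigl(\frac{\beta-\nu}{\beta+1}Q^{p-1}-1\Bigr).
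\end{equation}
The function $r^{d-2}Q^2D$ vanishes at $0$ and at infinity, and its derivative changes sign once, from positive to negative. Hence $D>0$, and $X$ increases from $0$ to $+\infty$.

Let $X(s_0)=\beta$ and write $H(s_0)=\beta b^2$ with $b>0$. By~\eqref{EF},
\[
\frac d{ds}\bigl[\beta H+(X-\beta)^2\bigr]=2(X-\beta)D .
\]
The bracket therefore has its strict minimum $\beta^2b^2$ at $s_0$. It tends to $\beta^2$ at $-\infty$, so $b<1$. Moreover $|\dot H|\geq2H(b^2-H/\beta)^{1/2}$, and $H$ decreases away from $s_0$. Writing $H=\beta b^2\sech^2g$ with $g\geq0$, we get $|\dot g|\geq b$ for $s\neq s_0$. Thus
\begin{equation}\label{PT}
r^2V=\frac{(\beta+1)(\beta+2)}\beta H\leq(\beta+1)(\beta+2)\,b^2\sech^2\bigl(b(s-s_0)\bigr).
\end{equation}

If $h$ is $r^{-\nu}u(s)$ times a normalized spherical harmonic of degree $l$, then
\[
\int\bigl(|\nabla h|^2-Vh^2\bigr)=\int_\RR\bigl\{\dot u^2+\bigl((\nu+l)^2-r^2V\bigr)u^2\bigr\}\,ds .
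\]
The P\"oschl--Teller well in~\eqref{PT} has the eigenvalues $-b^2(\beta+1-j)^2$, for integers $0\leq j<\beta+1$. Since $b<1$ and $\beta\leq\nu+1$, the inequality $b(\beta+1-j)\geq\nu+l$ forces $j+l\leq1$. So a space of functions $u$ on which the above form is nonpositive has dimension at most $2$ if $l=0$, at most $1$ if $l=1$, and $0$ if $l\geq2$.

The form is nonpositive on the span of the threshold solutions and of the eigenfunctions of $L$ with eigenvalue less than $1$. Besides $Y_0$ and $\nabla Q$, there is thus room for only one such function, and it is radial. This proves the trichotomy.

For the last assertion, let $h=x\cdot\nabla Q+\frac d2Q$, which is orthogonal to $Q$, and let $s_p=\frac d2-\beta$. Integrating~\eqref{poho} gives
\[
M:=(p-1)\frac{\int Q^{p+1}}{\int Q^2}=\frac{2(\beta+1)}{\beta(1-s_p)}>\frac2{1-s_p}.
\]
We have $LQ=-(p-1)Q^p$ and $L(h-s_pQ)=-2Q$. Hence, for $t\in\RR$,
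\[
\frac{\langle L(tQ+h),tQ+h\rangle}{\|Q\|_{L^2}^2}=-Mt^2-(2t+s_p)(2+s_pM)\leq\frac{2(2+s_pM)}M<2 .
\]
The second radial min-max value of $L$ is therefore less than $2/\mathsf v$, where $\mathsf v=\|h\|_{L^2}^2/\|Q\|_{L^2}^2$.

For the probability measure proportional to $Q^2dx$, integration by parts shows that $X$ has mean $\frac d2$ and variance $\mathsf v$, and that $\dot X$ has mean $2\mathsf v$. Averaging $\beta\dot X>\beta H>X(2\nu-X)$ yields $(2\beta+1)\mathsf v>\frac14d(d-4)$. Since $2\beta\leq d$, the claim follows. \qed

\subsection{The exceptional set}
\begin{lemma}\label{le:disc}
The set $\mathcal E_d$ has finitely many points in each compact subinterval of $[1+\frac4d,p^*)$.
\end{lemma}
\begin{proof}
The soliton depends analytically on $p\in(1,p^*)$. Indeed, fix $p_0$ with soliton $Q_0$, and consider the Banach space of continuous radial $u$ such that $u/Q_0$ is bounded. Near $(p_0,Q_0)$, the map $(p,u)\mapsto u^p=Q_0^p(u/Q_0)^p$ is analytic with values in $e^{-(1+c)r}L^\infty$. By~\eqref{Qinf}, $(1-\Delta)^{-1}$ maps this space compactly into the first one. Since $L$ has no radial kernel, the implicit function theorem applies to $u=(1-\Delta)^{-1}u^p$, and its solution is the soliton by uniqueness.

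In particular, the second radial min-max value $\lambda(p)\in(0,1]$ of $L$ is continuous in $p$. Also $\lambda(p)\to0$ as $p\to1$. To see this, use $\langle L(gQ),gQ\rangle\leq\int|\nabla g|^2Q^2$ for $g$ in the span of $1$ and $r$. Combine it with the uncertainty inequality $\|Q\|_{L^2}^2\leq2\|(r-\bar r)Q\|_{L^2}\|\nabla Q\|_{L^2}$, valid for all $\bar r\in\RR$ when $d\geq3$. This gives
\[
\lambda(p)\leq\frac{4\|\nabla Q\|_{L^2}^2}{\|Q\|_{L^2}^2}=\frac{2d}{\beta-\nu}.
\]

Fix $\omega_0\in(0,1]$. The compact operator $V^{1/2}(-\Delta+1-\omega_0^2)^{-1}V^{1/2}$ on radial functions is analytic in $p$. Its positive eigenvalues are simple, by uniqueness for the radial ODE, so the second largest is analytic on $(1,p^*)$. By the Birman--Schwinger principle, this eigenvalue exceeds $1$ for $p$ close to $1$. It therefore equals $1$ only on a discrete subset of $(1,p^*)$.

This subset contains the powers of type (b) with $\omega=\omega_0$, or those of type (c) if $\omega_0=1$. On a compact interval $\lambda$ is bounded below, so only finitely many $\omega_0\in\Sigma\cup\{1\}$ have to be considered.
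\end{proof}

\section{Radiation of the internal mode}\label{S:prof}
In this section we assume case (b) with $\omega\notin\Sigma$. Let $m\geq1$ be the integer such that $m\omega<1<(m+1)\omega$, and fix $\sigma_0\in(1,(m+1)\omega)$.

For $\sigma\geq\sigma_0$, set $k_\sigma=(\sigma^2-1)^{1/2}$, and let $\psi_\sigma$ be the real regular radial solution of $L\psi=\sigma^2\psi$. The usual Volterra comparison with Bessel functions shows that it can be normalized so that, uniformly in $\sigma$, we have $|\psi_\sigma|\lesssim r^{-\frac{d-1}2}$ and
\begin{equation}\label{psi}
r^{\frac{d-1}2}\psi_\sigma=\sin(k_\sigma r+\vartheta_\sigma)+O\Bigl(\frac1{\sigma r}\Bigr)\quad(r\geq1),\qquad\vartheta_\sigma=\vartheta_\infty+O(\sigma^{-1}).
\end{equation}
Fix a smooth radial function $\chi\geq0$, not identically zero, supported in $\{1<r<2\}$. Set
\[
\Pi g=g-\langle g,Y\rangle Y,\qquad\chi_\sigma=\Pi(\chi\psi_\sigma).
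\]
Since $\langle Y,\psi_\sigma\rangle=0$, we have $\langle\chi_\sigma,\psi_\sigma\rangle=\langle\chi\psi_\sigma,\psi_\sigma\rangle\simeq1$. All functions of $(\theta,x)$ below are radial in $x$, and even and $2\pi$-periodic in $\theta$. We write $F=\sum_{n\geq0}F_n\cos n\theta$.

\begin{proposition}\label{pr:prof}
There exist $a_0,\alpha>0$ and, for $0<a\leq a_0$, a frequency $\Omega(a)$ and trigonometric polynomials
\[
W_a=aY\cos\theta+Z_a,\qquad\rho_a=\sum_{n>m}\gamma_n(a)\chi_{n\Omega(a)}\cos n\theta,
\]
of class $\mathcal C^1$ in $a$, such that $\Phi_a=Q+W_a$ satisfies
\begin{equation}\label{eq:prof}
\Omega^2\partial_\theta^2\Phi_a-\Delta\Phi_a+\Phi_a-f(\Phi_a)=-\rho_a-\tilde\rho_a,
\end{equation}
with the following properties.
\begin{enumerate}
\item We have $|\Omega-\omega|+a|\Omega'|\lesssim a^c$. The functions $Z_a$, $a\partial_aZ_a$, $\rho_a$, $a\partial_a\rho_a$ and their derivatives of order at most two in $(\theta,x)$ are $O(a^{1+c}e^{-\alpha r})$.
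\item The quantity $\Gamma(a)=(\sum_n\gamma_n(a)^2)^{1/2}$ is positive, and
\[
\sup_{\theta,x}\ \langle x\rangle^{2d}|\tilde\rho_a|=o(\Gamma(a))\qquad\text{as }a\to0 .
\]
\end{enumerate}
\end{proposition}

\subsection{Heuristic}\label{S:heur}
The internal mode and its harmonics in the gap decay more slowly than $Q$. At some distance $R\simeq|\log a|$, one of them reaches the size of $Q$. There, up to a constant factor, the profile looks like $e^{-\tau}\pm e^{-\kappa\tau}\cos n_*\theta$, where $\tau=r-R$.

The zero set of this function is tangent to light rays. Since $f$ is singular at $0$, these tangencies emit radiation whose harmonics decay only polynomially. The core of the soliton, where $\Phi_a>0$, contributes much less at high frequency.

The wave emitted inwards passes through the origin and may cancel the wave emitted outwards. However, their relative phase contains the term $2k_{n\Omega}R$, which is not linear in $n$. So the cancellation cannot occur for all harmonics at once.

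\subsection{Construction of the profile}
Let $0<\alpha<\kappa_m$, to be chosen small later, and set $\|F\|=\sup e^{\alpha r}|F|$. For $\Omega$ close to $\omega$ and radial $F$ with $\|F\|<\infty$, let $S_n(\Omega)F$ be the exponentially decaying radial solution $u$ of
\[
(L-n^2\Omega^2)u=\begin{cases}F,&0\leq n\leq m,\ n\neq1,\\ \Pi F,\quad\text{with }\langle u,Y\rangle=0,&n=1,\\ F-\gamma_n[F]\chi_{n\Omega},&n>m,\end{cases}
\]
where $\gamma_n[F]=\langle F,\psi_{n\Omega}\rangle/\langle\chi_{n\Omega},\psi_{n\Omega}\rangle$.

\begin{lemma}\label{le:ode}
The maps $\gamma_n$ and $S_n:e^{-\alpha r}L^\infty\to e^{-\alpha\langle x\rangle}W^{2,\infty}$ are well defined and smooth in $\Omega$. These maps and their first derivatives in $\Omega$ have norm at most $C\langle n\rangle^C$.
\end{lemma}
\begin{proof}
For $n\leq m$, this follows from Proposition~\ref{pr:spec} and the Fredholm alternative.

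Let $n>m$ and $k=k_{n\Omega}$. On $[1,\infty)$, the function $r^{\frac{d-1}2}u$ solves a one-dimensional equation with an integrable potential. The Volterra equation from infinity, with kernel $k^{-1}\sin k(r-r')$, gives its unique decaying solution, with a uniform bound.

On $[0,2]$, take the regular solution which vanishes at $0$. It is bounded by Gronwall's lemma for $(u')^2+k^2u^2$, where the term $\frac{d-1}ru'$ has a favorable sign.

The right-hand side is orthogonal to $\psi_{n\Omega}$, so these two solutions have the same Wronskian with $\psi_{n\Omega}$. They thus differ by a multiple of $\psi_{n\Omega}$ and can be glued. The remaining bounds follow from the equation and from its derivative in $\Omega$.
\end{proof}

Let $N(W)=f(Q+W)-f(Q)-VW$ and $c_0=\min(1,p-1)$. For $\|W\|+\|\tilde W\|\lesssim a$,
\begin{equation}\label{lip}
\|N(W)-N(\tilde W)\|\lesssim a^{c_0}\|W-\tilde W\|.
\end{equation}
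Let $\zeta$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $n_a=\exp(|\log a|^{1/2})$. With $W=aY\cos\theta+Z$, consider the system
\begin{equation}\label{fix}
Z=\sum_{n\geq0}\zeta(n/n_a)\,S_n(\Omega)N(W)_n\cos n\theta,\qquad\Omega^2=\omega^2-\frac1a\langle N(W)_1,Y\rangle .
\end{equation}
Every power of $n_a$ is $a^{-o(1)}$. Substitute the second equation into the first. By~\eqref{lip} and Lemma~\ref{le:ode}, we obtain a contraction of $\{\|Z\|\leq a\}$, with Lipschitz constant $a^{c_0-o(1)}$. This map is $\mathcal C^1$ in $(a,Z)$, and its derivative in $a$ is $O(a^{c_0-o(1)})$.

Its fixed point $Z_a$ satisfies (i), and~\eqref{eq:prof} holds with
\begin{equation}\label{gam}
\gamma_n(a)=\zeta(n/n_a)\gamma_n[N(W_a)_n],\qquad\tilde\rho_a=\bigl(1-\zeta(D_\theta/n_a)\bigr)N(W_a).
\end{equation}
It remains to prove (ii).

\subsection{The tail of the profile}
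For $0\leq n\leq m$, let $h_n$ be the solution of $(L-n^2\omega^2)h_n=0$ on $r>0$ with
\begin{equation}\label{hn}
h_n(r)=r^{-\frac{d-1}2}e^{-\kappa_nr}\bigl(1+O(r^{-1})\bigr).
\end{equation}
We say that a function depending on $a$ has \emph{bounded degree} if it is a trigonometric polynomial in $\theta$ whose degree is bounded independently of $a$.

\begin{lemma}\label{le:tail}
There exist integers $k_*\geq1$ and $1\leq n_*\leq m$, and constants $b\neq0$ and $c_1\in(0,p-1)$, such that the following holds for all small $\alpha$ and, given $\alpha$, for all small $a$. Set
\[
\kappa=\kappa_{n_*},\qquad\mu=\frac{1-\kappa}{k_*},\qquad B=a^{k_*}|b|h_{n_*},
\]
and let $R=\mu^{-1}|\log a|+O(1)$ satisfy $B(R)=Q(R)$. Then
\begin{align}
|W_a|&\lesssim Qe^{\mu(r-R)}+e^{-(1+c_1)R}&&\text{for }r\leq R,\label{in}\\
|W_a-\operatorname{sgn}(b)B\cos n_*\theta|&\lesssim e^{-(1+c_1)R-\alpha r}&&\text{for }r\geq(1-\alpha)R.\label{out}
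\end{align}
Moreover, $\|W_a-T\|\lesssim e^{-(1+c_1)R}$ for some $T$ of bounded degree.
\end{lemma}

\begin{proof}
\emph{Formal expansion.} We solve~\eqref{fix} without the cutoff, in formal series
\[
W=\sum_{k\geq1}a^kW^k,\qquad\Omega^2=\omega^2+\sum_{k\geq1}a^k\lambda_k,\qquad\sum_{j\geq2}\binom pjQ^{p-j}(W)^j=\sum_{k\geq2}a^kN^k,
\]
with $W^1=Y\cos\theta$, up to an order $K$ determined below. Define
\[
\mathsf e(g)=\limsup_{r\to\infty}\frac1r\log\frac{\sup_\theta|g|}Q,\qquad\mu_k=\max_{j\leq k}\frac{\mathsf e(W^j)}j .
\]
Thus $g$ decays exponentially if $\mathsf e(g)<1$, and $\mu_1=1-\kappa_1$.

Suppose that $W^1,\dots,W^{k-1}$ are known and that $k\mu_{k-1}\leq1$. The equation at order $k$ expresses $(L-n^2\omega^2)W_n^k$ as a linear combination of $N_n^k$, the $W_n^j$ with $j<k$, the function $Y$, and compactly supported functions. The exponent $\mathsf e$ of this source is at most
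\[
e_k=\max\bigl(k\mu_{k-1}-(p-1),\,(k-1)\mu_{k-1}\bigr),\qquad0<e_k<k\mu_{k-1}\leq1 .
\]
Hence $W^k$ is well defined. By variation of constants, $\mathsf e(W_n^k)\leq e_k$ for $n>m$. For $n\leq m$, we have $\mathsf e(W_n^k-b_n^kh_n)\leq e_k$ for some constant $b_n^k$. It follows that either $\mu_k=\mu_{k-1}$, or $k\mu_k=1-\kappa_n$ for some $1\leq n\leq m$. In both cases $k\mu_k\leq1$.

The procedure stops at an order $K$ such that $\mu:=\mu_K$ satisfies
\[
K\mu\leq1<(K+1)\mu,\qquad K\leq(1-\kappa_1)^{-1}\leq2\omega^{-2}.
\]
Some pair $(k,n)$ satisfies $\mathsf e(W_n^k)=k\mu$. Any such pair has $1\leq n\leq m$ and $k\mu=1-\kappa_n$. Since $\omega\notin\Sigma$, there is exactly one such pair $(k_*,n_*)$. So, for some $b\neq0$, all $k\leq K$ and $r\geq1$,
\begin{equation}\label{Wk}
W^k=\mathbf 1_{k=k_*}\,b\,h_{n_*}\cos n_*\theta+O\bigl(Qe^{(k\mu-c)r}\bigr).
\end{equation}
Nothing so far depends on $\alpha$.

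\emph{Error estimate.} Let $T=\sum_{k\leq K}a^kW^k$. Since $a\simeq e^{-\mu R}$, we have
\[
|a^kW^k|\lesssim Qe^{k\mu(r-R)},\qquad|a^kN^k|\lesssim Q^pe^{k\mu(r-R)}.
\]
We claim that, with $c$ independent of $\alpha$,
\begin{equation}\label{res}
\Bigl|N(T)-\sum_{k=2}^Ka^kN^k\Bigr|\lesssim e^{-(1+c)R-c(r-R)_+}.
\end{equation}
For $r\leq R-C$ with $C$ large, $|T|\leq Q/2$. Taylor's formula then bounds the left-hand side by $Q^pe^{(K+1)\mu(r-R)}\lesssim e^{-\min(p,(K+1)\mu)R}$. For $r\geq R-C$, \eqref{Wk} gives $Q+|T|\lesssim e^{-R-c(r-R)}$, and each term is separately $O(e^{-pR-c(r-R)})$. This proves~\eqref{res}.

Insert $T$ in~\eqref{fix} and expand the operators $S_n(\Omega)$, $n\leq K$, around $\omega$. By the construction of the $W^k$, the first equation holds up to an error of norm
\[
O\bigl(a^{K+1}+e^{-(1+c-\alpha)R+o(R)}\bigr).
\]
By the contraction property, $\|W_a-T\|$ satisfies the same bound. Together with~\eqref{Wk}, this proves the lemma, with $c_1$ independent of $\alpha$.
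\end{proof}

\subsection{High harmonics of the nonlinear term}
Define
\[
M=\mathbf 1_{r\geq(1-\alpha)R}\ f\bigl(Q+\operatorname{sgn}(b)B\cos n_*\theta\bigr).
\]

\begin{lemma}\label{le:high}
If $\alpha$ is small enough, there is a function $T$ of bounded degree such that
\[
\|N(W_a)-M-T\|\lesssim e^{-(p+c)R}.
\]
\end{lemma}
\begin{proof}
In the outer region $r\geq(1-\alpha)R$, we have $Q+B+|W_a|\lesssim e^{-(1-2\alpha)R-\alpha r}$. Hence, by~\eqref{out},
\begin{gather}
|N(W_a)|\lesssim e^{-p(1-2\alpha)R-\alpha r},\label{o1}\\
\bigl|N(W_a)-M+f(Q)+\operatorname{sgn}(b)VB\cos n_*\theta\bigr|\lesssim e^{-(p+c_1-2p\alpha)R-\alpha r}.\label{o2}
\end{gather}

Suppose that $\|W_a-T\|\leq h\lesssim e^{-(1+c_1)R}$ with $T$ of bounded degree. By Lemma~\ref{le:tail}, this holds for some $h$. In the inner region $r<(1-\alpha)R$, estimate~\eqref{in} gives
\[
|W_a|+|T|\lesssim e^{-\alpha\mu R}Q,\qquad Q^{p-2}(|W_a|+|T|)\lesssim e^{-c_2R},
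\]
with $c_2>0$ independent of $\alpha$. The second bound implies $|N(W_a)-N(T)|\lesssim e^{-c_2R-\alpha r}h$. By the first, $N(T)$ differs from a Taylor polynomial in $T$ of large fixed degree by $O(e^{-3pR})$. Thus, for some $T'$ of bounded degree,
\begin{equation}\label{i1}
|N(W_a)-T'|\lesssim\bigl(e^{-c_2R}h+e^{-2pR}\bigr)e^{-\alpha r}\qquad\text{for }r<(1-\alpha)R .
\end{equation}

The linear operator which sends $N(W_a)$ to $Z_a$ in~\eqref{fix} has norm at most $e^{o(R)}$ and preserves bounded degree. By~\eqref{o1} and~\eqref{i1}, we may therefore replace $h$ by
\[
e^{o(R)}\bigl(e^{-c_2R}h+e^{-p(1-2\alpha)R}\bigr).
\]
After a bounded number of steps we reach $h=e^{-p(1-3\alpha)R}$. The lemma now follows from~\eqref{o2} and~\eqref{i1}, provided that $3p\alpha<\min(c_1,c_2,p-1-c_1)$.
\end{proof}

From now on $\alpha$ is fixed. The harmonics of $M$ are expressed through
\[
g_j(\xi)=\frac1\pi\int_{-\pi}^\pi f(\xi-\cos t)\cos jt\,dt,\qquad G_j(s)=\int_0^\infty\xi^{s-1}g_j(\xi)\,d\xi .
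\]

\begin{lemma}\label{le:mellin}
For $j\geq2$ and $0<\operatorname{Re}s<j-p$,
\begin{equation}\label{mellin}
G_j(s)=\frac{2^{1-p-s}}\pi\,\boldsymbol\Gamma(p+1)\cos\Bigl(\frac{\pi p}2\Bigr)\,\boldsymbol\Gamma(s)\sin\Bigl(\frac{\pi(s-j)}2\Bigr)\frac{\boldsymbol\Gamma\bigl(\frac{j-p-s}2\bigr)}{\boldsymbol\Gamma\bigl(\frac{j+p+s}2+1\bigr)},
\end{equation}
where $\boldsymbol\Gamma$ is Euler's function.
\end{lemma}
\begin{proof}
Since $g_j(\xi)=O(\xi^{\operatorname{Re}p-j})$ at infinity, both sides are holomorphic in $(p,s)$ for $\operatorname{Re}p>0$ and $0<\operatorname{Re}s<j-\operatorname{Re}p$. It suffices to take $p,s\in(0,1)$. In that case
\[
f(u)=C_p\int_0^\infty\sin(\lambda u)\lambda^{-p-1}d\lambda,\qquad C_p=\tfrac2\pi\boldsymbol\Gamma(p+1)\cos\tfrac{\pi p}2,
\]
and therefore
\[
g_j(\xi)=2C_p\int_0^\infty\sin\bigl(\lambda\xi-\tfrac{j\pi}2\bigr)J_j(\lambda)\lambda^{-p-1}d\lambda .
\]
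The integrals $\int_0^X\xi^{s-1}\sin(\lambda\xi-\frac{j\pi}2)\,d\xi$ are $O(\lambda^{-s})$ uniformly in $X$. As $X\to\infty$, they converge to $\lambda^{-s}\boldsymbol\Gamma(s)\sin\frac{\pi(s-j)}2$. We conclude by dominated convergence and Weber's formula
\[
\int_0^\infty J_j(\lambda)\lambda^{-q-1}d\lambda=2^{-q-1}\,\boldsymbol\Gamma\bigl(\tfrac{j-q}2\bigr)\big/\boldsymbol\Gamma\bigl(\tfrac{j+q}2+1\bigr).\qedhere
\]
\end{proof}

\subsection{End of proof of Proposition~\ref{pr:prof}}
Set $\tau=r-R$ and $\xi=Q/B$. In the outer region, $M=B^pf(\xi-\cos t)$, where $t$ is $n_*\theta$ or $n_*\theta+\pi$. By~\eqref{Qinf} and~\eqref{hn},
\begin{equation}\label{Bxi}
B=Q(R)e^{-\kappa\tau}\bigl(1+O(\langle\tau\rangle/R)\bigr),\qquad\xi=e^{-(1-\kappa)\tau}\bigl(1+O(1/R)\bigr).
\end{equation}
Where $\xi\geq2$, subtract from $f(\xi-\cos t)$ its Taylor polynomial in $\cos t$ of large fixed degree. Where $\xi<2$, subtract nothing. The resulting function $\tilde f(\xi,t)$ satisfies
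\begin{equation}\label{dom}
B^p\bigl(|\tilde f|+|\partial_t\tilde f|+|\xi\partial_\xi\tilde f|\bigr)\lesssim Q(R)^pe^{-c|\tau|}\qquad(\xi\neq2).
\end{equation}

\emph{Upper bound on $\tilde\rho_a$.} The operator $1-\zeta(D_\theta/n_a)$ annihilates functions of bounded degree. It is bounded on $L^\infty$, and it has norm $O(1/n_a)$ from Lipschitz functions to $L^\infty$. By~\eqref{gam}, \eqref{dom} and Lemma~\ref{le:high},
\begin{equation}\label{upper}
\langle x\rangle^{2d}|\tilde\rho_a|\lesssim n_a^{-1}R^{2d}Q(R)^p+e^{-(p+c)R}=o\bigl(Q(R)^p\bigr).
\end{equation}

\emph{Lower bound on $\Gamma$.} Let $n=jn_*$, with $j$ large and $j\leq R$. Write $k(j)=k_{n\Omega}$ and
\[
s_j=\frac{p\kappa-ik(j)}{1-\kappa}.
\]
In the outer region $M_n=\pm B^pg_j(\xi)$. Use~\eqref{psi}, \eqref{Bxi}, \eqref{dom} and the change of variable $\tau\mapsto e^{-(1-\kappa)\tau}$. We find, uniformly in $j$,
\begin{equation}\label{Mn}
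\langle M_n,\psi_{n\Omega}\rangle=\pm\frac{|\mathbb S^{d-1}|}{1-\kappa}Q(R)^pR^{\frac{d-1}2}\Bigl\{\operatorname{Im}\bigl(e^{i(k(j)R+\vartheta_{n\Omega})}G_j(s_j)\bigr)+O(R^{-1})\Bigr\}.
\end{equation}
By Lemma~\ref{le:high}, the same formula holds for $\langle N(W_a)_n,\psi_{n\Omega}\rangle$.

We apply Stirling's formula to~\eqref{mellin}, with
\[
u=-\operatorname{Im}s_j=\frac{jn_*\Omega}{1-\kappa}+O(j^{-1}).
\]
The product of $\boldsymbol\Gamma(s_j)$ and the sine has modulus of order $j^{\operatorname{Re}s_j-1/2}$. The quotient has modulus of order $j^{-p-1-\operatorname{Re}s_j}$. Up to a convergent term, the total phase is
\[
u\log\frac{|j+iu|}u+j\Bigl(\arg(j+iu)-\frac\pi2\Bigr),
\]
which is homogeneous of degree one in $(j,u)$. Hence, uniformly for $\Omega$ near $\omega$,
\begin{equation}\label{stir}
G_j(s_j)=C_\Omega\,j^{-p-\frac32}e^{ij\varphi_\Omega}(1+o(1))\qquad(j\to\infty).
\end{equation}
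Here $\varphi_\Omega$ is real, and $|C_\Omega|\gtrsim1$ because $p$ is not an odd integer.

Let $x_j=k(j)R+j\varphi_\Omega+\arg C_\Omega+\vartheta_\infty$, and fix an integer $q\geq2p+2$. Let $\Delta^q$ denote the $q$-th forward difference in $j$. Since $k(j)=(j^2n_*^2\Omega^2-1)^{1/2}$,
\[
|\Delta^qx_j|=\frac{q!\,R}{2n_*\Omega\,j^{q+1}}(1+o(1)).
\]
Choose $j_0\simeq R^{1/(q+1)}$ so that $|\Delta^qx_{j_0}|\to1$ as $a\to0$. Since $1\notin\pi\mathbb Z$, one of the numbers $x_{j_0},\dots,x_{j_0+q}$ is at distance at least $2^{-q-1}$ from $\pi\mathbb Z$. For the corresponding index, the term in braces in~\eqref{Mn} has modulus at least
\[
cj_0^{-p-\frac32}-CR^{-1}\gtrsim R^{-\frac12}.
\]
As $n\leq n_a$, we conclude that $\Gamma(a)\geq|\gamma_n(a)|\gtrsim Q(R)^p$. With~\eqref{upper}, this proves (ii). \qed

\section{Linear estimates}
We now assume $p\notin\mathcal E_d$. In case (a), everything which involves $Y$, $\rho_a$, $\Gamma$ or the parameter $z$ below is to be omitted.

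We write $\|g\|_\pm$ for the $L^2$ norm of $\langle x\rangle^{\pm d}g$, and $\|\bg\|_\pm$ for the $\HH$ norm of $\langle x\rangle^{\pm d}\bg$. The notation $\tn{\cdot}_\pm$ means the $L^2$ norm in time of these quantities. Norms \emph{along a path} $y$ have their weight centered at $y(t)$. Set
\[
\mathbf G\bg(t)=\int_{-\infty}^tU(t-s)\bg(s)\,ds,\qquad\mathcal R(\bg)=\Bigl\|\int_\RR U(-s)\bg(s)\,ds\Bigr\|_\HH .
\]
For scalar $g$, let $\mathcal Gg$ be the first component of $\mathbf G(0,g)$, and let $\mathcal R(g)=\mathcal R((0,g))$.

\subsection{Free estimates}
For $|b|\leq1+|t|/2$,
\begin{equation}\label{kernel}
\|\langle x-b\rangle^{-d}U(t)\langle x\rangle^{-d}\|_{\HH\to\HH}\lesssim\langle t\rangle^{-3/2}.
\end{equation}
Indeed, for large $|t|$, cut off both weights at distance $|t|/10$ from their centers. This produces an error $O(|t|^{-d})$. In the remaining operator, the kernel of $U(t)$ is evaluated in $\{|x|\leq\frac34|t|\}$, where it is smooth and all its derivatives are $O(|t|^{-d/2})$.

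By~\eqref{kernel}, Young's inequality and the $TT^*$ argument, along any path with $|\dot y|\leq\frac12$,
\begin{equation}\label{local}
\tn{U(t)\bu}_-\lesssim\|\bu\|_\HH,\qquad\tn{\mathbf G\bg}_-+\mathcal R(\bg)\lesssim\tn{\bg}_+ .
\end{equation}

We also need a Strichartz space $\mathcal S$ and a space $\mathcal S'$ for the sources. If $d=3$, take $\mathcal S=L^p_tL^{2p}_x$ and $\mathcal S'=L^1_tL^2_x$. If $d\geq4$, then~\eqref{range} allows us to choose
\[
q_1\in\Bigl[\frac{2(d+2)}d,\frac{2(d+1)}{d-1}\Bigr],\qquad q_2\in\Bigl[\frac{2(d+2)}d,\frac{2(d+1)}{d-2}\Bigr],\qquad\frac{p-1}{q_2}=1-\frac2{q_1}.
\]
We then take $\mathcal S=L_t^{q_1}H_x^{1/2,q_1}\cap L_{t,x}^{q_2}$ and $\mathcal S'=L_t^{q_1'}H_x^{1/2,q_1'}$.

The Strichartz estimates~\cite{St,IMN} state that $\|(U(t)\bu)_1\|_{\mathcal S}\lesssim\|\bu\|_\HH$ and $\mathcal R(F)\lesssim\|F\|_{\mathcal S'}$. The time exponents are larger than $2$ in $\mathcal S$ and smaller than $2$ in $\mathcal S'$. So~\eqref{local} and the Christ--Kiselev lemma~\cite{CK} give
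\begin{equation}\label{str}
\|\mathcal GF\|_{\mathcal S}+\sup_t\|\mathbf G(0,F)\|_\HH+\tn{\mathbf G(0,F)}_-\lesssim\|F\|_{\mathcal S'},\qquad\|(\mathbf G\bg)_1\|_{\mathcal S}\lesssim\tn{\bg}_+ .
\end{equation}
Finally, $\|f(u)\|_{\mathcal S'}\lesssim\|u\|_{\mathcal S}^p$. For $d\geq4$, this is the fractional chain rule~\cite{CW}.

\subsection{Estimates for a soliton at rest}
Fix a smooth function $w\geq0$, supported in $(-1,1)$, with $\int w^2=1$.

\begin{lemma}\label{le:static}
Let $u,e,h$ be real functions on $\RR^{1+d}$ such that $\tn u_-$, $\tn e_-$ and $\tn h_+$ are finite. Assume that
\[
u=\mathcal Gg+e,\qquad g=Vu+h .
\]
\begin{enumerate}
\item We have $\tn u_-\lesssim\tn h_++\tn e_-+\|\langle u,Y\rangle\|_{L^2_t}+\|\langle u,\nabla Q\rangle\|_{L^2_t}$.
\item Let $h=w(t/A)\rho_a(\theta_0+\Omega(a)t,x)$, with $a$ small and $A$ large. Then
\[
A\,\Gamma(a)^2\lesssim\mathcal R(g)^2+\tn e_-^2,
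\]
with a constant independent of $a$, $\theta_0$ and $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
A hat denotes the Fourier transform in time. It turns $\mathcal G$ into a boundary value $G(\sigma)$ of the resolvent $(-\Delta+1-\sigma^2)^{-1}$. These operators are bounded from $\|\cdot\|_+$ to $\|\cdot\|_-$. They are compact, continuous in $\sigma\in\RR$, and tend to $0$ at infinity. This follows from~\eqref{kernel} and the limiting absorption principle~\cite{Ag}.

The kernel of $1-G(\sigma)V$ is trivial for $|\sigma|>1$, since there are no embedded eigenvalues or resonances~\cite{Ag}. It is trivial for $|\sigma|=1$, since the threshold is regular. For $|\sigma|<1$, it lies in the span of $Y$ and $\nabla Q$. A compactness argument gives, uniformly in $\sigma$,
\[
\|\varphi\|_-\lesssim\|(1-G(\sigma)V)\varphi\|_-+|\langle\varphi,Y\rangle|+|\langle\varphi,\nabla Q\rangle| .
\]
Plancherel's theorem then yields (i).

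For $\sigma\geq\sigma_0$, the symmetry of $G(\sigma)$ gives
\[
\langle\hat h,\psi_\sigma\rangle=\langle\hat g,\psi_\sigma-G(\sigma)V\psi_\sigma\rangle-\langle\hat e,V\psi_\sigma\rangle .
\]
The function $\psi_\sigma-G(\sigma)V\psi_\sigma$ is a radial solution of the free Helmholtz equation, bounded in $\|\cdot\|_-$. It is thus a bounded multiple of $k_\sigma^{(d-1)/2}\int_{\mathbb S^{d-1}}e^{ik_\sigma x\cdot\mathsf n}d\mathsf n$. On the other hand, if $\mathcal F$ is the space-time Fourier transform,
\begin{equation}\label{shell}
\mathcal R(g)^2=C\int_{\RR^d}|\mathcal Fg(\langle\xi\rangle,\xi)|^2d\xi .
\end{equation}
Using polar coordinates and $d\sigma\leq dk_\sigma$, we obtain
\begin{equation}\label{fgr}
\int_{\sigma_0}^\infty|\langle\hat h(\sigma),\psi_\sigma\rangle|^2d\sigma\lesssim\mathcal R(g)^2+\tn e_-^2 .
\end{equation}

Now take $h$ as in (ii), and let $n>m$ and $|\sigma-n\Omega|\leq c/A$. Then $\langle\chi_{n\Omega},\psi_\sigma\rangle\gtrsim1$, by~\eqref{psi} for large $n$ and by continuity for bounded $n$. All the pairings $\langle\chi_{n'\Omega},\psi_\sigma\rangle$ are bounded. Since $\hat w$ decays rapidly and $\hat w(0)\neq0$,
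\[
|\langle\hat h(\sigma),\psi_\sigma\rangle|\geq cA|\gamma_n|-\frac CA\sum_{n'}\frac{|\gamma_{n'}|}{\langle n-n'\rangle^2}.
\]
For large $A$, the left-hand side of~\eqref{fgr} is therefore at least $cA\Gamma(a)^2$.
\end{proof}

\section{Proof of Theorem~\ref{th:1}}
Let $\pp$ satisfy~\eqref{stab}. The symbol $o(1)$ now denotes quantities which tend to $0$ with $\delta$. They may depend on a large parameter $A$, which is chosen before $\delta$. Implicit constants depend neither on $A$ nor on $\delta$.

\subsection{Decomposition of the solution}
For small $z=ae^{i\theta}$ and small $v$, let $\PP(z,v)$ be the Cauchy data at $t=0$ of
\[
(t,x)\mapsto\Phi_a(\theta+\Omega(a)t',x'),
\]
with $(t',x')$ as in~\eqref{boost}. In the same way, let $\rho(z,v)$ and $\tilde\rho(z,v)$ be the values at $t=0$ of the boosted sources. For $a=0$, we set $\Phi_0=Q$, $\Omega=\omega$ and $\rho_0=\tilde\rho_0=\Gamma=0$.

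By Lorentz invariance, $\PP(z,v)(\cdot-y)$ solves~\eqref{nlkg} with right-hand side $-\rho-\tilde\rho$ when the parameters follow the flow
\begin{equation}\label{flow}
\dot z=i\ell_v^{-1}\Omega(|z|)z,\qquad\dot v=0,\qquad\dot y=v .
\end{equation}
By Proposition~\ref{pr:prof}(i), this vector field is Lipschitz. Also, $\PP(z,v)(\cdot-y)$ and $\rho(z,v)(\cdot-y)$ are $\mathcal C^1$ in $(z,v,y)$ for the norms $\|\cdot\|_+$, including at $z=0$.

\begin{lemma}\label{le:rho}
For $|z|+|v|\lesssim\delta$, we have $\|\rho(z,v)\|_+\lesssim\Gamma(|z|)$ and
\[
|\langle\rho(z,v),Y\rangle|+|\langle\rho(z,v),\nabla Q\rangle|+\|\tilde\rho(z,v)\|_+\leq o(1)\Gamma(|z|).
\]
\end{lemma}
\begin{proof}
The bound on $\tilde\rho$ follows from Proposition~\ref{pr:prof}(ii). By~\eqref{psi},
\[
\chi_{n\Omega}=\chi(r)r^{-\frac{d-1}2}\sin(n\Omega r+\vartheta_\infty)+O(n^{-1}e^{-cr}),
\]
and $\sum|\gamma_n|/n\lesssim\Gamma$. On $\{t=0\}$ we have $t'=-v\cdot x'$. So the main terms sum to Fourier series, with coefficients of modulus at most $|\gamma_n|$, in the variables $\theta+\Omega(\pm|x'|-v\cdot x')$. The radial derivatives of these variables are bounded away from zero. Parseval's identity along each ray gives the first bound.

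The pairing of the $n$-th term with $Y$ or $\nabla Q$ is $O(|\gamma_n|/n)$, by integration by parts along rays. It is also $O(n|v||\gamma_n|)$, because it vanishes for $v=0$. By the Cauchy--Schwarz inequality, the sum is $O(|v|^{1/4}\Gamma)$.
\end{proof}

At the origin, the derivatives of $\PP(z,v)(\cdot-y)$ in $(z,v,y)$ are $(Y,0)$, $(0,-\omega Y)$, $(0,-\nabla Q)$ and $(-\nabla Q,0)$. The implicit function theorem gives $\mathcal C^1$ parameters such that
\begin{equation}\label{decomp}
\pp=\PP(z,v)(\cdot-y)+\et,\qquad\eta_1,\eta_2\perp Y(\cdot-y),\ \nabla Q(\cdot-y),
\end{equation}
and $|z|+|v|+\|\et\|_\HH\lesssim\delta$. Unless stated otherwise, weighted norms are taken along $y$. Set
\[
\mathsf n(t)=\|\et(t)\|_-+\Gamma(|z(t)|),\qquad\mathsf m(t)=|\dot z-i\ell_v^{-1}\Omega z|+|\dot v|+|\dot y-v| .
\]

Let $\varphi$ be the first component of $\PP(z,v)(\cdot-y)$, and let
\[
K=f(\varphi+\eta_1)-f(\varphi)-f'(\varphi)\eta_1 .
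\]
Define $F=K\mathbf 1_{|\eta_1|\geq|\varphi|}$ if $d=3$, and $F=f(\eta_1)$ if $d\geq4$. In both cases,
\begin{equation}\label{F}
|F|\lesssim|\eta_1|^p,\qquad\|F\|_{\mathcal S'}\lesssim\|\eta_1\|_{\mathcal S}^p .
\end{equation}
Where $|\eta_1|<|\varphi|$, we have $|K-F|\lesssim|\varphi|^{p-2}\eta_1^2+|\eta_1|^p$. Where $|\eta_1|\geq|\varphi|$ and $d\geq4$, we have $|K-F|\lesssim|\varphi||\eta_1|^{p-1}+|\varphi|^{p-1}|\eta_1|$, with $p-1<\frac d{d-2}$. Hence
\[
|K-F|\lesssim e^{-c|x-y|}\bigl(|\eta_1|^{1+c}+|\eta_1|^{\frac d{d-2}}\bigr),\qquad|f'(\varphi)-V(\cdot-y)|\lesssim\delta^ce^{-c|x-y|}.
\]
By the Sobolev inequality and Lemma~\ref{le:rho}, the equation of $\et$ takes the form
\begin{equation}\label{eq:eta}
\partial_t\et=\mathcal A\et+(0,F)+\bg,\qquad\bg=\bigl(0,\,V(\cdot-y)\eta_1+\rho(z,v)(\cdot-y)\bigr)+\bg',
\end{equation}
with $\|\bg'\|_+\lesssim\mathsf m+o(1)\mathsf n$.

Differentiate the orthogonality conditions in~\eqref{decomp}. The linear terms cancel, because $Y$ and $\nabla Q$ are eigenfunctions of $L$. Using~\eqref{F} and Lemma~\ref{le:rho}, we obtain
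\begin{equation}\label{mod}
\mathsf m+\|\bg'\|_+\leq o(1)\mathsf n,\qquad\|\bg\|_+\lesssim\|\eta_1\|_-+\Gamma(|z|)+o(1)\mathsf n .
\end{equation}
In particular, $|\dot y|+|\dot z|\lesssim\delta$.

\begin{proposition}\label{pr:main}
For $T>0$, let $\mathcal N=\|\mathsf n\|_{L^2(0,T)}$ and $\mathcal D=\delta+\|F\|_{\mathcal S'(0,T)}$. If $\delta$ is small enough, then $\mathcal N\lesssim\mathcal D$, uniformly in $T$.
\end{proposition}

We prove this in the next two subsections.

\subsection{Localization in time}
Extend $\et$, $\bg$ and $\mathsf n$ by zero outside $[0,T]$, and extend $y$ by constants. Let $\be=\et-\mathbf G\bg$. On $[0,T]$, the function $\be$ solves the free equation with data $\et(0)$ and source $F$. In particular, $\mathcal R(\bg)=\|\et(T)-\be(T)\|_\HH\lesssim\mathcal D$. For $t>T$, $\be$ is a free wave of norm $\mathcal R(\bg)$, and it vanishes for $t<0$. By~\eqref{local} and~\eqref{str},
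\begin{equation}\label{e}
\tn\be_-+\mathcal R(\bg)\lesssim\mathcal D .
\end{equation}

For $\tau\in\RR$, set $w_\tau(t)=w((t-\tau)/A)$ and
\[
\be_\tau=w_\tau\et-\mathbf G(w_\tau\bg).
\]

\begin{lemma}\label{le:win}
For each $\tau$, let $y_\tau(t)=y(\tau)+v_\tau(t-\tau)$ with $|v_\tau|\lesssim\delta$, and measure $\be_\tau$ along $y_\tau$. Then
\[
\frac1A\int_\RR\bigl(\tn{\be_\tau}_-^2+\mathcal R(w_\tau\bg)^2\bigr)d\tau\lesssim\mathcal D^2+A^{-1/2}\mathcal N^2 .
\]
\end{lemma}
\begin{proof}
Let $b_A(t)=\min(1,|t|/A)$. We use
\begin{equation}\label{win}
\frac1A\int|w_\tau(t)-w_\tau(s)|^2d\tau\lesssim b_A(t-s)^2,\qquad\int\langle t\rangle^{-3/2}b_A(t)\,dt\lesssim A^{-1/2}.
\end{equation}
For small $\delta$, we have $|y_\tau-y|\leq1$ on the support of $w_\tau$. So $|y_\tau(t)-y(s)|\leq1+|t-s|/2$ whenever $t$ or $s$ lies in this support. By~\eqref{kernel},
\[
\|\be_\tau(t)\|_-\lesssim w_\tau(t)\|\be(t)\|_-+\int\langle t-s\rangle^{-3/2}|w_\tau(t)-w_\tau(s)|\,\|\bg(s)\|_+\,ds .
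\]
The bound for $\be_\tau$ follows from Minkowski's inequality in $\tau$, Young's inequality in $t$, and~\eqref{mod}, \eqref{e}, \eqref{win}.

Next,
\[
\mathcal R(w_\tau\bg)^2=\iint w_\tau(t)w_\tau(s)\bigl(U(t-s)\bg(s),\bg(t)\bigr)_\HH\,ds\,dt,
\]
and $A^{-1}\int w_\tau(t)w_\tau(s)\,d\tau=1+O(b_A(t-s))$. By~\eqref{kernel} and~\eqref{win}, the integral with respect to $d\tau/A$ equals $\mathcal R(\bg)^2+O(A^{-1/2}\mathcal N^2)$.
\end{proof}

\subsection{End of proof of Proposition~\ref{pr:main}}
Set $u_\tau=w_\tau\eta_1$ and $\mathsf n_\tau=\|\mathsf n\|_{L^2(\tau-A,\tau+A)}$, so that $\int\mathsf n_\tau^2d\tau=2A\mathcal N^2$.

\emph{Control of the dispersive part.} Take $v_\tau=0$. By~\eqref{eq:eta}, \eqref{mod} and $|\dot y|\lesssim\delta$,
\[
w_\tau\bg=\bigl(0,\,V(\cdot-y(\tau))u_\tau+w_\tau\rho(z,v)(\cdot-y)\bigr)+\br_\tau,\qquad\tn{\br_\tau}_+\leq o(1)\mathsf n_\tau .
\]
By~\eqref{decomp}, the pairings of $u_\tau$ with $Y(\cdot-y(\tau))$ and $\nabla Q(\cdot-y(\tau))$ are $o(1)\mathsf n_\tau$ in $L^2_t$.

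Apply Lemma~\ref{le:static}(i), with $e$ the first component of $\be_\tau+\mathbf G\br_\tau$. Square the result and integrate with respect to $d\tau/A$. By~\eqref{local} and Lemmas~\ref{le:rho} and~\ref{le:win},
\begin{equation}\label{A}
\tn{\eta_1}_-^2\lesssim\mathcal D^2+\int_0^T\Gamma(|z|)^2dt+\bigl(A^{-1/2}+o(1)\bigr)\mathcal N^2 .
\end{equation}

\emph{Control of the internal mode.} Let $A\leq\tau\leq T-A$, take $v_\tau=v(\tau)$, and write $z(\tau)=ae^{i\theta_0}$. Let $(t',x')$ be the coordinates~\eqref{boost} with velocity $v_\tau$ and origin $(\tau,y(\tau))$. We claim that
\begin{equation}\label{freeze}
w_\tau\bg=(0,g_\tau)+\br_\tau,\qquad g_\tau=V(x')u_\tau+w(t'/A)\rho_a(\theta_0+\Omega(a)t',x'),
\end{equation}
where $\tn{\br_\tau}_+\leq o(1)(\mathsf n_\tau+\Gamma(a))$ along $y_\tau$.

The term $\bg'$ and the change of potential are treated as before. Next, by~\eqref{mod} and Gronwall's lemma, for $|t-\tau|\leq A$ the parameters differ by $o(1)\mathsf n_\tau$ from the solution of~\eqref{flow} with the same values at time $\tau$. Since $\rho$ is Lipschitz in the parameters, we may replace $\rho(z,v)(\cdot-y)$ by $\rho_a(\theta_0+\Omega t',x')$.

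Finally, $t-\tau=\ell_{v_\tau}(t'+v_\tau\cdot x')$. So $w_\tau(t)-w(t'/A)$ is $O(\delta\langle x'\rangle)$ and is supported in $\{|t'|\leq A+|x'|\}$. By Parseval's identity in $t'$, its contribution is $o(1)\Gamma(a)$. This proves the claim.

The operator $\mathcal G$ commutes with Lorentz transformations. For scalar functions, the norms $\tn\cdot_\pm$ along $y_\tau$ are equivalent to the same norms in the coordinates $(t',x')$. By~\eqref{shell} and the invariance of $d\xi/\langle\xi\rangle$, the quantity $\mathcal R(g_\tau)$ changes by a bounded factor. We can thus apply Lemma~\ref{le:static}(ii) in these coordinates, and obtain
\[
A\,\Gamma(|z(\tau)|)^2\lesssim\mathcal R(w_\tau\bg)^2+\tn{\be_\tau}_-^2+o(1)\bigl(\mathsf n_\tau^2+\Gamma(|z(\tau)|)^2\bigr).
\]
Integrate with respect to $d\tau/A$, and use $\Gamma\lesssim\delta$ for $\tau$ within distance $A$ of $0$ or $T$. By Lemma~\ref{le:win},
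\begin{equation}\label{B}
\int_0^T\Gamma(|z|)^2dt\lesssim A\delta^2+\mathcal D^2+\bigl(A^{-1/2}+o(1)\bigr)\mathcal N^2 .
\end{equation}

\emph{Conclusion.} From $\et=\mathbf G\bg+\be$, together with~\eqref{local}, \eqref{mod} and~\eqref{e},
\[
\mathcal N^2\lesssim\mathcal D^2+\tn{\eta_1}_-^2+\int_0^T\Gamma(|z|)^2dt+o(1)\mathcal N^2 .
\]
Insert~\eqref{A} and~\eqref{B}. Fix $A$ large and then take $\delta$ small. The terms in $\mathcal N^2$ on the right are absorbed, and Proposition~\ref{pr:main} follows. \qed

\subsection{Scattering}
The value of $A$ is now fixed. By~\eqref{str}, \eqref{F}, \eqref{mod} and Proposition~\ref{pr:main},
\[
\|\eta_1\|_{\mathcal S(0,T)}+\|\mathsf n\|_{L^2(0,T)}\lesssim\delta+\|\eta_1\|_{\mathcal S(0,T)}^p .
\]
The left-hand side is finite, continuous in $T$, and vanishes at $T=0$. It is therefore $O(\delta)$ for all $T$. Hence $\|F\|_{\mathcal S'}$ and $\tn\bg_+$ are finite on $(0,\infty)$. By the bounds on $\mathcal R$, the function $U(-t)\et(t)$ converges in $\HH$ to some $\et_+$. By~\eqref{kernel} and density, $\|\et(t)\|_-\to0$.

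We also have $\int_0^\infty\Gamma(|z(t)|)^2dt<\infty$. The function $z$ is Lipschitz, while $\Gamma$ is continuous and vanishes only at $0$, by Proposition~\ref{pr:prof}. Thus $z(t)\to0$. Then~\eqref{mod} gives $\dot y-v\to0$.

Conservation of momentum now yields $P(\QQ_{v(t)})\to P(\pp)-P(\et_+)$. Since $P(\QQ_v)=\ell_vv\|\partial_1Q\|_{L^2}^2$, the velocity $v(t)$ has a limit $v_\infty=O(\delta)$. With~\eqref{decomp}, this gives~\eqref{asymp}. The statement on $\mathcal E_d$ is Lemma~\ref{le:disc}, so Theorem~\ref{th:1} is proved. \qed

\section{Proof of Theorem~\ref{th:2}}
We adapt the shooting argument of~\cite[Section~6]{KMM}, adding a translation parameter. A solution close to the translates of $(Q,0)$ can be written as
\[
\pp(t,\cdot+y(t))=(Q,0)+b_+\YY_++b_-\YY_-+\bu,\qquad u_1,u_2\perp Y_0,\quad u_1\perp\nabla Q .
\]
Let $\mathsf d=|b_+|+|b_-|+\|\bu\|_\HH$. The last orthogonality condition gives $|\dot y|\lesssim\mathsf d$. Since $\langle\nabla Q,Y_0\rangle=0$, projecting the equation on $Y_0$ yields
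\begin{equation}\label{b}
|\dot b_\pm\mp\nu_0b_\pm|\lesssim\mathsf d^{1+c}.
\end{equation}
The energy expands as
\begin{equation}\label{en}
2\bigl(E(\pp)-E(Q,0)\bigr)=-4\nu_0^2b_+b_-+\|u_2\|_{L^2}^2+\langle Lu_1,u_1\rangle+O(\mathsf d^{2+c}),
\end{equation}
and $\langle Lu_1,u_1\rangle\gtrsim\|u_1\|_{H^1}^2$.

Let $\varepsilon=\|\ee\|_\HH$, which we may assume to be positive. For the initial data of the theorem, $b_+(0)=h+O(\varepsilon)$. Fix $C_1$ such that $\pm b_+(0)>\varepsilon$ for $h=\pm C_1\varepsilon$, and let $|h|\leq C_1\varepsilon$.

As long as $|b_+|\leq\varepsilon$ and $\mathsf d$ is small, \eqref{en} gives $\mathsf d\lesssim\varepsilon+|b_-|$, while~\eqref{b} gives $|b_-|\lesssim\varepsilon+\sup\mathsf d^{1+c}$. By continuity, the solution exists and satisfies $\mathsf d\leq C\varepsilon$ as long as $|b_+|\leq\varepsilon$. When $|b_+|$ reaches $\varepsilon$, \eqref{b} shows that $\frac d{dt}b_+^2>0$.

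Let $I_\pm$ be the set of $h$ for which $b_+$ starts outside $[-\varepsilon,\varepsilon]$, or first leaves it, with the sign $\pm$. These two sets are disjoint and nonempty. They are open, by transversality and continuity of the flow. So they cannot cover the interval $[-C_1\varepsilon,C_1\varepsilon]$, and any remaining value of $h$ gives the required solution. \qed

\end{document}
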